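# An algebraic convergence rate for singularly perturbed stochastic differential games, via a quantitative theorem on sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider fully coupled nonlinear zero-sum stochastic differential games with two time scales. Both players may control every coefficient. The fast variable is periodic and nondegenerate, and the slow diffusion may degenerate arbitrarily. We prove that the effective Isaacs equation satisfies the comparison principle, and that the values converge at an algebraic rate whose exponent depends only on the slow dimension. The main tool is a Crandall–Ishii lemma in which the test paraboloids touch on balls of polynomial size. It also gives an algebraic error estimate for monotone schemes for degenerate nonconvex Isaacs equations in every dimension.

## 1. Introduction

### 1.1 The problem

Two players choose controls $e=(e_1,e_2)$ in a product of compact metric spaces. The state $(x_s,y_s)\in\mathbb R^n\times\mathbb T^m$ obeys
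$$dx_s=b\,ds+\sigma\,dW_s,\qquad dy_s=\varepsilon^{-1}f\,ds+\varepsilon^{-1/2}\tau\,dW_s,$$
and the payoff is $\mathbb E[\int_0^t\ell\,ds+g(x_t)]$. The coefficients $b,\sigma,f,\tau,\ell$ are functions of $(x,y,e)$. For some $L\ge1$ we assume:

**(A)** The coefficients and $g$ are continuous, bounded by $L$, and $L$-Lipschitz in $(x,y)$. Moreover $\tau\tau^T\ge L^{-1}I$.

Write $\operatorname{val}$ for either $\max_{e_1}\min_{e_2}$ or $\min_{e_2}\max_{e_1}$, and let $\Sigma_\varepsilon=\binom{\sigma}{\tau/\sqrt\varepsilon}$. By [FS], the lower (respectively upper) value is the viscosity solution of
$$\partial_tu^\varepsilon=\operatorname{val}\Big\{\tfrac12\operatorname{tr}(\Sigma_\varepsilon\Sigma_\varepsilon^TD^2_{(x,y)}u^\varepsilon)+b\cdot D_xu^\varepsilon+\varepsilon^{-1}f\cdot D_yu^\varepsilon+\ell\Big\},\qquad u^\varepsilon|_{t=0}=g.\tag{1}$$

Put
$$\mathcal A^e_{x,y}(q,Z)=\tfrac12\operatorname{tr}(\tau\tau^TZ)+f\cdot q,\qquad H^e(x,y,p,X)=\tfrac12\operatorname{tr}(\sigma\sigma^TX)+b\cdot p+\ell .$$
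The effective Hamiltonian $\bar F(x,p,X)$ is the unique constant for which the cell problem
$$\operatorname{val}\{\mathcal A^e_{x,y}(D\chi,D^2\chi)+H^e(x,y,p,X)\}=\bar F(x,p,X)\quad\text{on }\mathbb T^m\tag{2}$$
has a viscosity solution $\chi$, called a corrector. The reduced model is
$$\partial_tv=F(x,D_xv,D_x^2v),\qquad v|_{t=0}=g,\tag{3}$$
with $F=\bar F$. The basic question is whether, and how accurately, (3) approximates (1).

### 1.2 Previous results

**Two-scale games.** Goldys, Yang and Zhou [GYZ] prove an $O(\varepsilon)$ error for linear-quadratic games with additive noise, using Riccati equations. Their paper is our starting point.

For nonlinear games, Alvarez and Bardi [AB1, AB2] show that the relaxed semilimits of $u^\varepsilon$ are sub- and supersolutions of (3). This gives convergence, without a rate, provided (3) has a comparison principle. Comparison has been verified under additional structure, such as fast dynamics independent of $x$ or a nondegenerate slow diffusion; see [AB2, M].

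Ghilli and Marchi [GM] obtain rates, even for unbounded $y$, when the fast process is uncontrolled, is independent of $x$, and enters only through a source term.

**Periodic homogenization.** Rates are known for first-order equations [CDI]. For second-order equations they are known under uniform ellipticity: see [CM] for convex equations, [CS2] for nonconvex equations with a nonexplicit exponent, and [ST] under a Cordes condition.

**Monotone schemes.** The same obstacle is well known in numerical analysis. Monotone schemes converge [BS], but error estimates for second-order equations have required one of the following:

- convexity [K1, BJ];
- one space dimension [J1], or special structure such as an obstacle problem [J2, BMZ];
- uniform ellipticity [CS1, K2, Tu].

To my knowledge, no rate was known for general degenerate Isaacs equations in any of these problems.

### 1.3 Results

Symmetric matrices carry the operator norm, and other matrices the Frobenius norm. Call symmetric matrices $(X,Y)$ a *$\Lambda$-pair* if
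$$|X|,|Y|\le\Lambda,\qquad X\xi\cdot\xi-Y\xi'\cdot\xi'\le\Lambda|\xi-\xi'|^2\quad\text{for all }\xi,\xi'.$$
We use the standard structure conditions:

**(F1)** $F$ is continuous, nondecreasing in $X$, and $L$-Lipschitz in $(p,X)$, and $|F(x,0,0)|\le L$.

**(F2)** For every $\Lambda>0$ and every $\Lambda$-pair $(X,Y)$,
$$F(x,p,X)-F(x',p,Y)\le L\big(\Lambda|x-x'|^2+(1+|p|)|x-x'|\big).$$

Up to the value of $L$, every Isaacs operator with bounded Lipschitz $b,\sigma,\ell$ satisfies them. They imply comparison for (3) among functions bounded on finite time intervals, and existence of a unique solution $v$ in that class [CIL].

**Theorem 1 (two-scale games).** *Assume (A). Then $\bar F$ satisfies (F1) and (F2) with a constant depending only on $n,m,L$. If $v$ solves (3) with $F=\bar F$, then for $0<\varepsilon<1$,*
$$\sup_{[0,T]\times\mathbb R^n\times\mathbb T^m}|u^\varepsilon(t,x,y)-v(t,x)|\le C(n,m,L,T)\,\varepsilon^{1/(48n+108)}.$$

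For a quadratic polynomial $P$ in $z=(t,x)$, set $R_P(z)=1+|DP(z)|+|D^2P|$.

**Theorem 2 (monotone schemes).** *Let $F$ satisfy (F1) and (F2), let $g$ be as in (A), and let $0<\delta<1$. Let $\mathcal G\subset[0,\infty)\times\mathbb R^n$ be closed. Suppose $\mathcal S[w](z)$ is defined for $w\in C(\mathcal G)$ and $z=(t,x)\in\mathcal G$ with $t>\delta$, and satisfies:*

1. *If $w_1\le w_2$ on $\mathcal G\cap\bar B_\delta(z)$ with equality at $z$, then $\mathcal S[w_1](z)\ge\mathcal S[w_2](z)$.*
2. *For quadratic $P$, $\;|\mathcal S[P]-\partial_tP+F(x,D_xP,D_x^2P)|(z)\le K\delta R_P(z)$.*

*Let $u\in C(\mathcal G)$ satisfy $\mathcal S[u]=0$ for $t>\delta$, $|u-g|\le K\sqrt\delta$ for $t\le\delta$, and $|u|\le K(1+t)$. Then*
$$|u-v|\le C(n,L,K,T)\,\delta^{1/(16n+36)}\quad\text{on }\mathcal G\cap\{t\le T\}.$$

Both theorems rest on a statement that involves no equation. Write $(p,X)\in J^+_\delta u(z)$ if $u(z)$ is finite and
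$$u(z+\xi)\le u(z)+p\cdot\xi+\tfrac12X\xi\cdot\xi\quad\text{for all }|\xi|\le\delta.$$
Define $J^-_\delta$ by the reverse inequality.

**Theorem 3 (quantitative theorem on sums).** *There is $c_d\in(0,1]$ with the following property. Let $u,-v:\mathbb R^d\to[-\infty,\infty)$ be upper semicontinuous and let $\Lambda>0$. Suppose*
$$u(z)-v(z')-\tfrac\Lambda2|z-z'|^2$$
*has a finite global maximum at $(z_0,z_0')$, and put $p_0=\Lambda(z_0-z_0')$. Let $r>0$, $0<\eta\le1$ and*
$$\delta=c_d\,\eta^{4d+4}\,r .$$
*Then there are $z,z',p,p'$ and a $6\Lambda$-pair $(X,Y)$ such that*
$$(p,X+\eta\Lambda I)\in J^+_\delta u(z),\qquad(p',Y-\eta\Lambda I)\in J^-_\delta v(z'),$$
$$|z-z_0|,\,|z'-z_0'|\le r,\qquad|p-p_0|,\,|p'-p_0|\le\Lambda r .$$

**Scope.** The exponents are not claimed to be optimal. Since (A) requires bounded data and periodic $y$, Theorem 1 does not contain the linear-quadratic model of [GYZ].

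The rate $O(\varepsilon)$ of that model is false under (A). Take $n=m=1$, $b=\cos2\pi y$, $\tau=1$, $\sigma=f=\ell=0$ and $g=\min(|x|,1)$. Then $v=g$, while the central limit theorem gives $u^\varepsilon(1,0,y)\ge c\sqrt\varepsilon$ for small $\varepsilon$.

Theorem 1 also covers periodic homogenization. If $m=n$, $\tau=\sigma$ and $b=f=0$, then $u^\varepsilon(t,x,x/\sqrt\varepsilon)$ is the value of the game with coefficients $\sigma,\ell$ evaluated at $(x,x/\sqrt\varepsilon,e)$. The resulting exponent is independent of the ellipticity constants.

### 1.4 Method

The classical theorem on sums uses Alexandrov's theorem, which does not control the radius of contact. We argue differently. If Theorem 3 fails, we obtain two monotone schemes that are strictly ordered on quadratics. We interpolate between them and differentiate the solution $w$ in the interpolation parameter. Both $x$ and $Dw$ solve the linearized equation up to controlled terms, so they provide a $2d$-dimensional family of perturbations. The maximum points of these perturbations lie in a $d$-dimensional space. Counting them produces a ball on which $w$ is nearly quadratic, and this is a contradiction.

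Several ingredients come from earlier work. Counting maximum points is in the spirit of the Alexandrov–Bakelman–Pucci estimate and Jensen's lemma [Je]. Differentiating in a parameter is used in Evans's adjoint method [E2]. Testing on balls of fixed radius is due to Caffarelli and Souganidis [CS1, CS2]. Section 4 is a Bernstein-type argument, and Section 5 uses Evans's perturbed test functions [E1].

## 2. Proof of Theorem 3

In this section constants depend only on $d$. Let $U,V:\mathbb R^d\to\mathbb R$ satisfy
$$U+|x|^2\text{ is convex},\qquad V-|x|^2\text{ is concave},\qquad-|x|^2\le U\le V\le|x|^2.\tag{4}$$
Let $0<\eta\le\frac12$ and $h=c_0\eta^{4d+7/2}$, where $c_0>0$ is small.

**Lemma 4.** *For every nonempty finite set $S=-S\subset\partial B_h$ there are $x,x'\in\bar B_1$, vectors $p,p'$, and symmetric matrices $X\le Y+2\eta I$ such that, for all $y\in S$,*
$$U(x+y)\le U(x)+p\cdot y+\tfrac12Xy\cdot y,\qquad V(x'+y)\ge V(x')+p'\cdot y+\tfrac12Yy\cdot y.\tag{5}$$

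*Proof.* Suppose the conclusion fails for some $S$. No constant below depends on $S$.

**Step 1: two monotone schemes.** For $\omega\in\mathbb R^S$ define
$$G^+(\omega)=\sup\{U(x)+l(0):\ |x|\le1,\ l\text{ affine},\ U(x+\cdot)+l\le\omega\text{ on }S\},$$
$$G^-(\omega)=\inf\{V(x)+l(0):\ |x|\le1,\ l\text{ affine},\ V(x+\cdot)+l\ge\omega\text{ on }S\}.$$
By (4), for any $y\in S$,
$$G^+(\omega)-h^2\le\tfrac12\big(\omega(y)+\omega(-y)\big)\le G^-(\omega)+h^2.$$
Hence $G^\pm$ are finite and $G^+\le G^-+2h^2$. Using also the choices $x=0$, $l=\mp h^2$, we get $|G^\pm(0)|\le h^2$.

Both maps are nondecreasing, and $G^\pm(\omega+l)=G^\pm(\omega)+l(0)$ for affine $l$. They are therefore $1$-Lipschitz in the sup norm. By definition,
$$G^+(U(x+\cdot))\ge U(x),\qquad G^-(V(x+\cdot))\le V(x)\qquad(|x|\le1).\tag{6}$$

We claim that
$$G^+(P)\le G^-(P)-\eta h^2\quad\text{for every polynomial }P\text{ of degree at most }2.\tag{7}$$
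Otherwise there are pairs $(x,l)$ and $(x',l')$, admissible for $G^+(P)$ and $G^-(P)$, with
$$U(x)+l(0)=P(0)-th^2,\qquad V(x')+l'(0)=P(0)-t'h^2,\qquad t<t'+\eta.$$
Since $|y|=h$ on $S$, (5) then holds with $X=D^2P+2tI$ and $Y=D^2P+2t'I$. This contradicts our assumption.

**Step 2: interpolation.** Put $\nu=\eta/200$ and
$$G_0(s,\omega)=\max\{G^-(\omega),\ G^+(\omega)+(\eta/2-s)h^2\}.$$
Note that $G_0(3,\cdot)=G^-$. Let $G$ be the convolution of $G_0$ with a smooth probability density supported in $\{|s|\le\nu,\ \|\omega\|_\infty\le\nu h^2\}$. Then $G$ is smooth with bounded first and second derivatives, $|G-G_0|\le2\nu h^2$, and $-h^2\le\partial_sG\le0$. The derivatives $\pi_y=\partial G/\partial\omega(y)$ satisfy
$$\pi_y\ge0,\qquad\sum_y\pi_y=1,\qquad\sum_y\pi_y\,y=0.$$
Moreover,
$$\partial_sG(s,\omega)=0\quad\text{if }s\ge0\text{ and }\|\omega-P\|_\infty\le\eta h^2/8\text{ for some quadratic }P.\tag{8}$$
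Indeed, within distance $(2\nu,2\nu h^2)$ of such a point, (7) shows that the first entry of $G_0$ exceeds the second by at least $(\eta/4-6\nu)h^2>0$.

Let $A_1w(x)$ and $A_2w(x)$ be the averages of $w$ over $B_{\sqrt\nu h}(x)$ and $B_{4h}(x)$. For continuous $w$ define
$$\mathcal T_sw(x)=(1-\nu)\,G\big(s,(A_1w(x+y))_{y\in S}\big)+\nu A_2w(x).$$
This operator is monotone, has range $4h$, and commutes with translations and with the addition of affine functions. By (4), $A_1U\ge U-\nu h^2$ and $A_2U\ge U-16h^2$, with the symmetric upper bounds for $V$. So (6) gives
$$\mathcal T_0U\ge U+\tfrac4{10}\eta h^2,\qquad\mathcal T_3V\le V+\tfrac1{10}\eta h^2\qquad\text{on }\bar B_1.\tag{9}$$

Let $\lambda=C_1/\eta$, where $C_1\ge100$ is fixed below. By (4), $V$ is Lipschitz on $B_2$ with a universal constant. Choose $\phi\in C^1(\mathbb R^d)$ with $|\phi-V|\le\lambda^{-2}$ on $\bar B_1$ and $|\phi|,|D\phi|\le N$, where $N=N(d)$. For $0\le s\le3$ solve
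$$\lambda(w_s-\phi)=h^{-2}(\mathcal T_sw_s-w_s)\quad\text{on }\mathbb R^d.\tag{10}$$
The map $w\mapsto(\mathcal T_sw+\lambda h^2\phi)/(1+\lambda h^2)$ is a contraction of $C_b(\mathbb R^d)$ and is $C^1$ in $(s,w)$. Thus $w_s$ exists and is a $C^1$ function of $s$ with values in $C_b$.

Since $|\mathcal T_s0|\le2h^2$, we have $|w_s|\le N+1$. Ball averages of continuous functions are $C^1$, so $w_s$ is $C^1$ in $x$. Translation invariance and the contraction estimate give $|Dw_s|\le N$.

**Step 3: the solution moves with $s$.** With $C_2=2N+4$, the function $U-w_0-C_2|x|^4$ attains its maximum at some $\bar x\in B_1$. Monotonicity, (9), and Taylor's formula for $|x|^4$ give
$$h^{-2}(\mathcal T_0w_0-w_0)(\bar x)\ge\tfrac4{10}\eta-C(|\bar x|^2+h^2).$$
Comparing the values at $\bar x$ and $0$, and using $U\le V\le\phi+\lambda^{-2}$ on $B_1$, gives
$$\lambda(w_0-\phi)(\bar x)\le\lambda w_0(0)+\lambda^{-1}-\lambda|\bar x|^4.$$
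Since $C|\bar x|^2-\lambda|\bar x|^4\le C^2/\lambda$, equation (10) yields
$$\lambda w_0(0)\ge\tfrac4{10}\eta-C(\lambda^{-1}+h^2).$$
The same argument at a minimum of $V-w_3+C_2|x|^4$ yields
$$\lambda w_3(0)\le\tfrac1{10}\eta+C(\lambda^{-1}+h^2).$$

Fix $C_1$ large and take $c_0$ small. Then $w_0(0)-w_3(0)\ge\eta/(5\lambda)$. Hence for some $s\in[0,3]$ the bounded continuous function $\psi=-\partial_sw_s$ satisfies
$$\mu:=\sup\psi\ge c\eta^2.$$
Fix this $s$ and write $w=w_s$.

**Step 4: a $2d$-parameter family of maxima.** The linearization of $\mathcal T_s$ at $w$ is
$$\Pi\varphi(x)=(1-\nu)\sum_y\pi_y(x)\,A_1\varphi(x+y)+\nu A_2\varphi(x).$$
This is integration against a probability measure on $B_{4h}(x)$ with barycenter $x$. Put $\mathcal L=h^{-2}(\Pi-I)$. Then $\mathcal L$ annihilates affine functions, and $\mathcal L|x|^2\le16$. Differentiating (10) in $s$ and in $x$ gives
$$(\lambda-\mathcal L)\psi=\theta,\qquad(\lambda-\mathcal L)Dw=\lambda D\phi,$$
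where
$$\theta(x)=-(1-\nu)h^{-2}\,\partial_sG\big(s,(A_1w(x+y))_{y\in S}\big)\in[0,1].$$

Choose $x_0$ with $\psi(x_0)\ge\mu/2$, and let $\rho=\mu/(8N+8)$. For $a,q\in\bar B_\rho$ set
$$\Psi_{a,q}(x)=\psi(x)+a\cdot Dw(x)+q\cdot(x-x_0)-\mu|x-x_0|^2.$$
This function is negative outside $B_2(x_0)$ and is at least $\mu/2-\rho N>0$ at $x_0$. So it attains its maximum, and every maximum point $\bar x$ lies in $B_2(x_0)$. At such a point,
$$-\mathcal L\Psi_{a,q}\le\theta+\lambda\rho(N+2)+16\mu-\lambda(\mu/2-\rho N)=\theta-\mu(\lambda/4-16)<\theta.$$
Since $\bar x$ is a global maximum, we deduce
$$0\le\nu h^{-2}\big(\Psi_{a,q}(\bar x)-A_2\Psi_{a,q}(\bar x)\big)\le-\mathcal L\Psi_{a,q}(\bar x)<\theta(\bar x)\le1.\tag{11}$$
In particular, $\theta(\bar x)>0$.

**Step 5: counting.** Cover $B_2(x_0)$ by $Ch^{-d}$ closed balls of radius $h$. For one of them, say $\bar B_h(x_1)$, the compact set
$$\mathcal Z=\{(a,q)\in\bar B_\rho\times\bar B_\rho:\ \Psi_{a,q}\text{ has a maximum point in }\bar B_h(x_1)\}$$
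has measure at least $c\rho^{2d}h^d$.

Let $B=B_{3h}(x_1)$ and define the seminorm
$$[\varphi]=\inf_{k\in\mathbb R}\frac1{|B|}\int_B|\varphi-k|.$$
If $\bar x\in\bar B_h(x_1)$, then $B\subset B_{4h}(\bar x)$. So (11) gives $[\Psi_{a,q}]\le Ch^2/\nu$ for $(a,q)\in\mathcal Z$. Subtracting two such functions,
$$[(a-a')\cdot Dw+(q-q')\cdot x]\le C_3h^2/\nu\qquad\text{for }(a,q),(a',q')\in\mathcal Z.\tag{12}$$

Since $[q\cdot x]\ge ch|q|$, each section of $\mathcal Z$ with $a$ fixed has diameter at most $Ch/\nu$. By Fubini's theorem, the projection $\mathcal Z'$ of $\mathcal Z$ onto the $a$ variable has measure at least $c\rho^{2d}\nu^d$. As $\mathcal Z'\subset\bar B_\rho$, its width in every direction is at least
$$c\rho^{d+1}\nu^d\ge c\eta^{3d+2}.$$

The set $\{a:\inf_q[a\cdot Dw+q\cdot x]\le C_3h^2/\nu\}$ is closed and convex, and by (12) it contains $\mathcal Z'-\mathcal Z'$. Its support function is thus at least $c\eta^{3d+2}$ on unit vectors, so it contains the ball of that radius about $0$. Applying this to the coordinate directions, we obtain a vector $q_0$ and a matrix $Q$ with
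$$\frac1{|B|}\int_B|Dw-q_0-Q(x-x_1)|\le Ch^2\eta^{-3d-3}.$$

Take $\zeta\in C_c^\infty(B)$ with $\int\zeta=h^d$ and $|D\zeta|\le C/h$. The identity $\int(\partial_iw\,\partial_j\zeta-\partial_jw\,\partial_i\zeta)=0$ gives $|Q-Q^T|\le Ch\eta^{-3d-3}$. So we may replace $Q$ by its symmetric part. Poincaré's inequality then gives a quadratic $P$ with
$$\frac1{|B|}\int_B|w-P|\le Ch^3\eta^{-3d-3}.$$

Finally, let $\bar x\in\bar B_h(x_1)$ be a maximum point of some $\Psi_{a,q}$. For $y\in S$ we have $B_{\sqrt\nu h}(\bar x+y)\subset B$, and so
$$|A_1w-A_1P|(\bar x+y)\le Ch^3\eta^{-7d/2-3}\le Cc_0\,\eta h^2.$$
The function $A_1P$ is quadratic. For small $c_0$, (8) therefore gives $\theta(\bar x)=0$, contradicting (11). ∎

**Lemma 5.** *Let $\delta=h\sqrt{\eta/6}$. There are $x,x'\in B_2$, vectors $p,p'$, and a symmetric matrix $M$ with $|M|\le3$, such that*
$$(p,M+2\eta I)\in J^+_\delta U(x),\qquad(p',M-2\eta I)\in J^-_\delta V(x').$$

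*Proof.* Apply Lemma 4 to an increasing sequence of sets $S$ with dense union, each containing the vectors $\pm h\mathbf e_i$ and $\pm h(\mathbf e_i+\mathbf e_j)/\sqrt2$ for $i\ne j$.

Adding (5) at $\pm y$ and using (4) gives $Xy\cdot y\ge-2h^2$ and $Yy\cdot y\le2h^2$ on $S$. Together with $X\le Y+2\eta I$, this bounds $X$ and $Y$. Then (5) bounds $p$ and $p'$. Passing to a subsequence, we obtain (5) on all of $\partial B_h$, with
$$-2I\le X\le Y+2\eta I\le(2+2\eta)I.$$

Put $M=X-\eta I$ and
$$\varphi(y)=U(x+y)-U(x)-p\cdot y-\tfrac12(M+2\eta I)y\cdot y.$$
Then $\varphi(0)=0$ and $\varphi\le-\eta h^2/2$ on $\partial B_h$. So $\varphi$ attains its maximum over $\bar B_h$ at an interior point $y_0$. Since $\varphi+3|y|^2$ is convex,
$$\varphi(y)\ge\varphi(y_0)-3|y-y_0|^2\ge-3|y-y_0|^2.$$
Hence $\operatorname{dist}(y_0,\partial B_h)\ge\delta$. This proves the claim for $U$ at the point $x+y_0$. The argument for $V$ is symmetric, because $M-2\eta I\le Y-\eta I$. ∎

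*Proof of Theorem 3.* We use the sup-convolution reduction from the appendix of [CIL]. After translating, subtracting affine functions and rescaling, we may assume
$$z_0=z_0'=p_0=0,\qquad u(0)=v(0)=0,\qquad\Lambda=1,\qquad r=20.$$
Thus $u(z)-v(z')\le\frac12|z-z'|^2$, and the functions
$$U(x)=\max_z\,(u(z)-|z-x|^2),\qquad V(x)=\min_z\,(v(z)+|z-x|^2)$$
satisfy (4). Apply Lemma 5 with $\eta/8$ in place of $\eta$, obtaining a radius $\delta_1=c\eta^{4d+4}$.

Let $z$ attain the maximum defining $U(x)$. From $-|x|^2\le\frac12|z|^2-|z-x|^2$ we get $|z|\le4|x|\le8$. The function $u(z)-|z-\cdot|^2$ touches $U$ from below at $x$, so $p=2(z-x)$ and $|p|\le20$. For $|\zeta|\le\delta_1$ and all $\xi$,
$$u(z+\xi)\le U(x+\zeta)+|z+\xi-x-\zeta|^2\le u(z)+p\cdot\xi+\tfrac12\big(M+\tfrac\eta4I\big)\zeta\cdot\zeta+|\xi-\zeta|^2.\tag{13}$$
Define
$$X\xi\cdot\xi=\min_\zeta\,(M\zeta\cdot\zeta+6|\xi-\zeta|^2),\qquad Y\xi\cdot\xi=\max_\zeta\,(M\zeta\cdot\zeta-6|\xi-\zeta|^2).$$
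The minimizer $\zeta=6(M+6I)^{-1}\xi$ satisfies $|\zeta|\le2|\xi|$. Inserting it in (13) gives $(p,X+\eta I)\in J^+_{\delta_1/2}u(z)$. Symmetrically, $(p',Y-\eta I)\in J^-_{\delta_1/2}v(z')$ for some $|z'|\le8$, and $|p'|\le20$.

Finally $|X|,|Y|\le6$, and choosing $\zeta=(\xi+\xi')/2$ in both definitions gives $X\xi\cdot\xi-Y\xi'\cdot\xi'\le3|\xi-\xi'|^2$. ∎

## 3. Approximate solutions and Theorem 2

Let $F$ satisfy (F1) and (F2). The solution of (3) satisfies $|v|\le L(1+t)$ and, on bounded time intervals,
$$|v(t,x)-v(t',x')|\le C\big(|x-x'|+|t-t'|^{1/2}\big).\tag{14}$$
These estimates are standard. The comparison argument of [CIL, §8] with (F2) gives $v(t,x)-v(t,x')\le e^{Ct}(\Lambda|x-x'|^2+L^2/\Lambda)$ for every $\Lambda>0$, which is the Lipschitz bound. For the time estimate, compare with $g_\kappa\pm C(\kappa+t/\kappa)$, where $g_\kappa$ is the datum at the earlier time mollified at scale $\kappa$.

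Call an upper semicontinuous $u:[0,\infty)\times\mathbb R^n\to[-\infty,\infty)$ a *$(\delta,K)$-subsolution* if:

- $u\le K(1+t)$ everywhere, and $u\le g+K\sqrt\delta$ for $t\le\delta$;
- whenever $z=(t,x)$ has $t>\delta$, and a quadratic $P$ satisfies $P\ge u$ on $\bar B_\delta(z)$ and $P(z)=u(z)$, we have
$$\partial_tP(z)-F(x,D_xP(z),D_x^2P)\le K\delta R_P(z).\tag{15}$$

**Proposition 6.** *For $0<\delta<1$, every $(\delta,K)$-subsolution satisfies*
$$u-v\le C(n,L,K,T)\,\delta^{1/(16n+36)}\quad\text{on }[0,T]\times\mathbb R^n.$$

*Proof.* We may assume that $\delta$ is small.

**Initial layer.** Fix $x_0$ and $0<\kappa\le1$. For $A>K$ let
$$P=g(x_0)+K\sqrt\delta+L\kappa+L|x-x_0|^2/\kappa+At.$$
If $u-P$ is positive somewhere, it has a positive maximum. At the maximum point, $t>\delta$ and $|x-x_0|^2\le C\kappa$. Then (15) gives $A\le C/\kappa+K\delta(A+C/\kappa)$. This is false if $K\delta\le\frac12$ and $A=C'/\kappa$ with $C'$ large. So $u\le P$, and optimizing in $\kappa$ gives
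$$u(t,x)\le g(x)+C(\sqrt\delta+\sqrt t+t).\tag{16}$$

**Doubling the variables.** Let $d=n+1$, and define $\Lambda,\eta,r$ by
$$\eta=r=\Lambda^{-4/3},\qquad\delta=c_d\eta^{4d+4}r.$$
Then $\Lambda^{-1/3}=C\delta^{1/(16n+36)}$. Let $0<\iota\le\Lambda^{-1/3}$ and $\gamma=C_*\Lambda^{-1/3}$, where $C_*$ is fixed below and $\delta$ is small enough that $\gamma\le1$. Set
$$\pi(z)=\gamma t+(t-T)_+^2+\iota\sqrt{1+|x|^2},\qquad\Phi(z,z')=u(z)-\pi(z)-v(z')-\tfrac\Lambda2|z-z'|^2.$$
It suffices to show that $\sup\Phi\le C\Lambda^{-1/3}$, since we can then take $z=z'$ and let $\iota\to0$.

Suppose $\sup\Phi>0$. The supremum is attained at some $(z_0,z_0')$ with $t_0,t_0'\le C$. Varying $z'$ and using (14) gives
$$|x_0-x_0'|\le C\Lambda^{-1},\qquad|t_0-t_0'|\le C\Lambda^{-2/3}.$$
If $\min(t_0,t_0')\le\Lambda^{-2/3}$, the desired bound follows from (14) and (16).

Otherwise, apply Theorem 3 to $u-\pi$ and $v$, extended by $-\infty$ and $+\infty$ for $t<0$. We obtain $z,z',p,p',X,Y$ with $t,t'>\delta$. Write $p=(p_t,p_x)$, and let $X_x,Y_x$ be the spatial blocks of $X,Y$. They form a $6\Lambda$-pair, and
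$$|x-x'|\le C/\Lambda,\qquad|p_x|\le C,\qquad|p|\le C\Lambda,\qquad|p-p'|\le2\Lambda r.$$

We have $\pi(z+\xi)\le\pi(z)+D\pi(z)\cdot\xi+\xi_t^2+\iota|\xi_x|^2$. Adding this quadratic to the test paraboloid for $u-\pi$ gives an admissible $P$ in (15), with $R_P(z)\le C\Lambda$. Therefore
$$\gamma+p_t\le F(x,p_x,X_x)+C(\eta\Lambda+\iota+\delta\Lambda).$$
Since $v$ is a viscosity supersolution,
$$p_t'\ge F(x',p_x',Y_x)-C\eta\Lambda.$$
Subtracting and using (F1) and (F2), we get
$$\gamma\le C(\Lambda r+\eta\Lambda+\iota+\delta\Lambda+\Lambda^{-1})\le C\Lambda^{-1/3},$$
with $C$ independent of $C_*$. This is a contradiction for $C_*$ large. ∎

*Proof of Theorem 2.* Extend $u$ by $-\infty$ off $\mathcal G$. If $P$ is as in (15), monotonicity gives $\mathcal S[P](z)\le\mathcal S[u](z)=0$, and consistency then gives (15). Proposition 6 bounds $u-v$. For the other bound, apply the same argument to $-u$ and the operator $-F(x,-p,-X)$, which also satisfies (F1) and (F2). ∎

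**Example.** Consider a one-scale game with bounded Lipschitz coefficients and arbitrary degeneracy. With $\xi$ a vector of independent random signs, its random-walk discretization is
$$u(t+\Delta,x)=\operatorname{val}\{\mathbb E\,u(t,x+\Delta b+\sqrt\Delta\,\sigma\xi)+\Delta\ell\},\qquad u(0,\cdot)=g.$$
It satisfies the hypotheses of Theorem 2 with $\delta=C\sqrt\Delta$; the initial estimate follows from the barriers $g_\kappa\pm C(\kappa+t/\kappa)$. Its error is therefore $O(\Delta^{1/(32n+72)})$.

## 4. The effective Hamiltonian

From now on we assume (A), and constants depend only on $n,m,L$. We use three standard facts.

**(a) Correctors.** The cell problem (2) is solvable for a unique constant [E1, AB2], and
$$|\bar F(x,p,X)|+\operatorname{osc}\chi+\operatorname{Lip}\chi\le C(1+|p|+|X|).\tag{17}$$
For the estimate, divide (2) by $1+|p|+|X|$. The result is a uniformly elliptic Isaacs equation with uniformly bounded Lipschitz data. The Harnack inequality [Tr] bounds the oscillation, and the interior Lipschitz estimate [IL] then applies. By comparison for (2), $\bar F$ has all the properties in (F1), except possibly continuity in $x$.

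**(b) The classical theorem on sums** [CIL, Theorem 3.2]. Suppose $u_1,u_2$ are continuous, $\varphi\in C^2$, and $u_1(z_1)-u_2(z_2)-\varphi(z_1,z_2)$ has a local maximum. For every $\iota>0$, at that point there are a limiting superjet $(D_1\varphi,Z_1)$ of $u_1$ and a limiting subjet $(-D_2\varphi,Z_2)$ of $u_2$ with
$$\operatorname{diag}(Z_1,-Z_2)\le D^2\varphi+\iota I.$$

**(c) A common control.** If $\Phi_1,\Phi_2$ are continuous, $\operatorname{val}\Phi_1\ge a_1$ and $\operatorname{val}\Phi_2\le a_2$, then some $e$ satisfies both $\Phi_1(e)\ge a_1$ and $\Phi_2(e)\le a_2$.

Define
$$\mathcal M(q,Z)=\sup\{\tfrac12\operatorname{tr}(AZ)+a\cdot q:\ L^{-1}I\le A\le L^2I,\ |a|\le L\},$$
so that $\mathcal A^e_{x,y}\le\mathcal M$.

**Lemma 7.** *There is $C_0=C_0(m,L)$ with the following property. If $\Gamma\subset\mathbb T^m$ is closed, $|\Gamma|\ge\frac12$, and $O\supset\Gamma$ is open, then some smooth $\varphi$ satisfies $1\le\varphi\le C_0$ on $\mathbb T^m$ and $\mathcal M(D\varphi,D^2\varphi)\le-\frac12$ outside $O$.*

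*Proof.* For $\theta>0$, choose a continuous $\zeta\ge0$ that vanishes on $\Gamma$ and equals $2/\theta$ near $\mathbb T^m\setminus O$. Comparison and Perron's method give a continuous solution of
$$\max\{\theta w-\mathcal M(Dw,D^2w)-1,\ w-\zeta\}=0,\qquad0\le w\le\min(\zeta,1/\theta).$$
The function $W=\max w-w\ge0$ is a viscosity supersolution of $-\mathcal M(-DW,-D^2W)\le1$. The weak Harnack inequality [Tr] gives
$$\|W\|_{L^s(\mathbb T^m)}\le C(\min W+1)=C$$
for some $s=s(m,L)>0$. Since $W=\max w$ on $\Gamma$, we get $\max w\le C'$, with $C'$ independent of $\theta,\Gamma,O$.

Take $\theta=1/(2C')$. Near $\mathbb T^m\setminus O$ we have $w<\zeta$, so $\mathcal M(Dw,D^2w)\le\theta w-1\le-\frac12$ there. This is a family of linear inequalities with constant coefficients, so it survives mollification. Let $\varphi$ be a fine mollification of $1+w$. ∎

**Proposition 8.** *$\bar F$ satisfies (F1) and (F2), with $L$ replaced by a constant $C(n,m,L)$.*

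*Proof.* Fix $x,x',p$ and a $\Lambda$-pair $(X,Y)$, and put $R=1+|p|+\Lambda$. Let $(\chi_1,F_1)$ solve (2) for $(x,p,X)$, and let $(\chi,F_2)$ solve it for $(x',p,Y)$. Normalize $\chi$ to have median zero, so that $|\chi|+|F_2|\le CR$. Write $H_2^e(y)=H^e(x',y,p,Y)$.

**Step 1: an auxiliary function.** Let $\varphi_\pm$ be given by Lemma 7 for $\Gamma=\{\pm\chi\le0\}$ and $O=\{\pm\chi<1\}$. Fix a smooth convex $j\ge0$ with $j=0$ on $(-\infty,1]$, $0\le j'\le1$ and $j(r)\ge r-2$. Set
$$\Theta(y,r)=r^2+N_1\sum_\pm\frac{j(\pm r)^2}{\varphi_\pm(y)}+N_2F_2\,r,\qquad N_1=8C_0^2,\quad N_2=2+16N_1.$$

Fix $y$ and $e$, and let $\mathcal A$ denote the operator $\mathcal A^e_{x',y}$ evaluated at $y$. Suppose $\omega$ is $C^2$ near $y$, with
$$\omega(y)=\chi(y),\qquad\mathcal A\omega=k:=F_2-H_2^e(y).$$
Put
$$w_\pm=j(\pm\omega),\qquad\beta_\pm=Dw_\pm-\frac{w_\pm}{\varphi_\pm}D\varphi_\pm,\qquad J^2=|D\omega|^2+|\beta_+|^2+|\beta_-|^2.$$
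We claim that, at $y$,
$$\mathcal A[\Theta(\cdot,\omega)]\ge cJ^2-C\big(1+(H_2^e)^2\big),\qquad|D[\Theta(\cdot,\omega)]|\le CRJ.\tag{18}$$

First, since $\omega^2\le2(w_+^2+w_-^2)+8$,
$$\mathcal A(\omega^2)=2\omega k+|\tau^TD\omega|^2\ge L^{-1}|D\omega|^2-k^2-2(w_+^2+w_-^2)-8.$$
Next, $\mathcal Aw_\pm\ge-|k|$, and $\mathcal A\varphi_\pm\le-\frac12$ if $w_\pm(y)>0$. Dropping the subscripts,
$$\mathcal A\Big(\frac{w^2}\varphi\Big)=\frac{2w}\varphi\,\mathcal Aw-\frac{w^2}{\varphi^2}\,\mathcal A\varphi+\frac{|\tau^T\beta|^2}\varphi\ge\frac{w^2}{4C_0^2}-4k^2+c|\beta|^2.$$
Finally,
$$\mathcal A(F_2\omega)=(k+H_2^e)k\ge\tfrac12k^2-\tfrac12(H_2^e)^2.$$
Adding these with weights $1,N_1,N_2$ proves the first inequality in (18). The second follows from $D(w^2/\varphi)=(w/\varphi)(Dw+\beta)$.

**Step 2: a modified corrector.** Let $0<\kappa\le c_1/R$, with $c_1$ small, and put $\chi_2=\chi-\kappa\Theta(\cdot,\chi)$. We have $\kappa|\partial_r\Theta|\le\frac12$ for $|r|\le\|\chi\|_\infty+1$. So any $C^2$ function $\tilde\omega$ touching $\chi_2$ from below at $y$ has locally the form $\omega-\kappa\Theta(\cdot,\omega)$, where $\omega$ is $C^2$ and touches $\chi$ from below at $y$.

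Suppose $e$ satisfies $\mathcal A\omega+H_2^e\le F_2$. Add to $\omega$ a nonnegative multiple of $|\cdot-y|^2$ to obtain equality. This leaves $D\tilde\omega(y)$ unchanged and does not decrease $\mathcal A\tilde\omega$. By (18), $|D\tilde\omega|\le2J$ and
$$\mathcal A\tilde\omega+H_2^e\le F_2-c_2\kappa|D\tilde\omega|^2+C\kappa\big(1+(H_2^e)^2\big).$$
This holds for every such $e$. Hence $\chi_2$ is a viscosity supersolution of
$$\operatorname{val}\big\{\mathcal A^e_{x',y}(D\chi_2,D^2\chi_2)+H_2^e-C\kappa(1+(H_2^e)^2)\big\}+c_2\kappa|D\chi_2|^2\le F_2.\tag{19}$$

**Step 3: a gain in the matrix inequality.** The function
$$\xi'\mapsto\Lambda|\xi-\xi'|^2-X\xi\cdot\xi+Y\xi'\cdot\xi'$$
is nonnegative and has Hessian at most $4\Lambda I$. It therefore dominates its squared gradient divided by $8\Lambda$, which equals $|Y\xi'+\Lambda(\xi'-\xi)|^2/(2\Lambda)$. Consequently
$$X\xi\cdot\xi-Y\xi'\cdot\xi'\le\tfrac32\Lambda|\xi-\xi'|^2-\frac{|Y\xi'|^2}{4\Lambda}.\tag{20}$$

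**Step 4: comparison.** For $0<\gamma\le\kappa$, let $(y,y')$ maximize
$$\chi_1(y)-\chi_2(y')-\frac{|y-y'|^2}{2\gamma}$$
over $\mathbb R^m\times\mathbb R^m$. Put $q=(y-y')/\gamma$ and $\Delta=|x-x'|+\gamma|q|$. By (b), (c) and (19), there is a control $e$ such that
$$F_1-F_2\le C\Delta^2/\gamma+C\Delta|q|+H_1-H_2+C\kappa(1+H_2^2)-c_2\kappa|q|^2,$$
where $H_1=H^e(x,y,p,X)$ and $H_2=H_2^e(y')$. Here we took $\iota=\kappa$ in (b).

Let $\sigma'=\sigma(x',y',e)$. Applying (20) to the columns of $\sigma(x,y,e)$ and $\sigma'$ gives
$$H_1-H_2\le C\Lambda\Delta^2-\frac{|Y\sigma'|^2}{8\Lambda}+C(1+|p|)\Delta.$$
Also $H_2^2\le C|Y\sigma'|^2+C(1+|p|)^2$. Since $\kappa\le c_1/\Lambda$, the terms containing $Y\sigma'$ have a nonpositive sum when $c_1$ is small. Using $\Lambda\le1/\gamma$, $|q|\le\Delta/\gamma$ and Young's inequality, we obtain
$$F_1-F_2\le C|x-x'|^2/\gamma+(C\gamma-c_2\kappa)|q|^2+C\kappa(1+|p|)^2.$$
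Take $\gamma$ to be a small fixed multiple of $\kappa$. Then
$$F_1-F_2\le C\big(|x-x'|^2/\kappa+\kappa(1+|p|)^2\big)\qquad\text{for all }0<\kappa\le c_1/R.$$

If $0<|x-x'|\le1$, the choice $\kappa=\min\{c_1/R,\ |x-x'|/(1+|p|)\}$ gives (F2). If $x=x'$, let $\kappa\to0$. If $|x-x'|>1$, (F2) follows from (17).

It remains to check continuity in $x$. For $\Lambda>2|X|$ put $X_\Lambda=\Lambda X(X+\Lambda I)^{-1}$. Then $(X_\Lambda,X)$ is a $\Lambda$-pair and $|X_\Lambda-X|\le2|X|^2/\Lambda$. Apply (F2) in both orders, let $x'\to x$, and then let $\Lambda\to\infty$. ∎

## 5. Proof of Theorem 1

Proposition 8 proves the first assertion. For the rate, set $\delta=\varepsilon^{1/3}$ and
$$\bar u(t,x)=\max_yu^\varepsilon(t,x,y).$$
We show that $\bar u$ is a $(\delta,C)$-subsolution for $F=\bar F$.

Comparison for (1) gives $|u^\varepsilon|\le L(1+t)$. The barriers $g_\kappa\pm C(\kappa+t/\kappa)$ do not depend on $y$, and they give $|u^\varepsilon-g|\le C\sqrt t$ for $t\le1$. It remains to verify (15).

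Let a quadratic $P$ touch $\bar u$ from above at $z_0=(t_0,x_0)$ on $\bar B_\delta(z_0)$, where $t_0>\delta$. Put $R=R_P(z_0)$. Let $\chi$ be a corrector for $(x_0,D_xP(z_0),D_x^2P)$, with effective constant $F_0$. By (17), we can fix $C_4$ with $\operatorname{osc}\chi<C_4R$. Set
$$\tilde P(z)=P(z)+C_4R\delta\,|z-z_0|^2.$$
Maximize
$$u^\varepsilon(z,y)-\tilde P(z)-\varepsilon\chi(y')-\frac{\varepsilon R}{2\delta}|y-y'|^2$$
over $\bar B_\delta(z_0)\times\mathbb R^m\times\mathbb R^m$. The maximum exists by periodicity, and taking $z=z_0$ shows that it is at least $-\varepsilon\max\chi$. When $|z-z_0|=\delta$, the function is at most
$$-C_4R\varepsilon-\varepsilon\min\chi<-\varepsilon\max\chi.$$
So any maximum point $(z,y,y')$, with $z=(t,x)$, is interior.

The vector $q=R(y-y')/\delta$ is a subgradient of $\chi$ at $y'$. By (17), $|q|\le CR$, and hence $|y-y'|\le C\delta$.

Apply (b) to $u^\varepsilon$ and $\varepsilon\chi$, treating $t$ as one of the variables. Use (c) to choose a common control $e$ in the subsolution inequality for (1) and the supersolution inequality for (2). Let unprimed coefficients be evaluated at $(x,y,e)$ and primed ones at $(x_0,y',e)$. In the variables $(t,x,y,y')$, test the matrix inequality on the vectors
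$$\big(0,\ \sigma_i,\ \varepsilon^{-1/2}\tau_i,\ \varepsilon^{-1/2}\tau_i'\big),$$
where $i$ runs over the columns. Subtracting the two viscosity inequalities gives
$$\begin{aligned}\partial_t\tilde P(z)-F_0\le{}&\frac R{2\delta}|\tau-\tau'|^2+(f-f')\cdot q+C\iota/\varepsilon\\&+H^e(x,y,D_x\tilde P(z),D_x^2\tilde P)-H^e(x_0,y',D_xP(z_0),D_x^2P).\end{aligned}$$
We have
$$|x-x_0|+|y-y'|\le C\delta,\qquad|D\tilde P(z)-DP(z_0)|+|D^2\tilde P-D^2P|\le CR\delta.$$
Letting $\iota\to0$ therefore gives $\partial_tP(z_0)-F_0\le CR\delta$, which is (15).

Proposition 6 now yields
$$u^\varepsilon-v\le\bar u-v\le C\delta^{1/(16n+36)}=C\varepsilon^{1/(48n+108)}\qquad\text{for }t\le T.$$
For the opposite bound, replace $(u^\varepsilon,g,\ell)$ by their negatives and exchange the players. This preserves (A), replaces $\bar F$ by $-\bar F(x,-p,-X)$, and replaces $v$ by $-v$. ∎
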